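\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Global rigidity of actions by isometries]{Global rigidity of Diophantine group actions by isometries on compact Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth (resp. analytic) group actions which are conjugate, with low regularity, to an action by isometries of a compact Riemannian manifold. Under a Diophantine condition on the isometries, we prove that a $C^1$ conjugacy can always be replaced by a smooth (resp. analytic) one. This removes all smallness assumptions from a theorem of Stolovitch and Zhao and lowers its regularity threshold to one. The threshold cannot be lowered to zero: every Diophantine translation of $\T^d$, $d\geq2$, is topologically but not $C^1$ conjugate to some smooth diffeomorphism. This answers a question of Fayad and Krikorian in the negative. In the smooth category, the Diophantine condition is also necessary.
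\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article is about the regularity of conjugacies to group actions by isometries. Throughout, $M$ is a closed connected Riemannian manifold of dimension $n$, and ``smooth'' means $C^\infty$. In analytic statements, $M$ and its metric are real analytic. We are given an action $\pi$ of a finitely generated group $G$ by isometries of $M$, and an action $\rho$ by smooth or analytic diffeomorphisms such that $\rho=h\pi h^{-1}$ for a homeomorphism $h$. We ask how regular $h$ must be for $\rho$ to be smoothly or analytically conjugate to $\pi$.

For Diophantine rotations of the circle, no regularity of $h$ is needed. This was proved near rotations by Arnold \cite{Ar} and Moser \cite{Mo}, and globally by Herman \cite{He}, Yoccoz \cite{Yo} and Fayad-Khanin \cite{FKh}. In higher dimension the theory is mostly perturbative, see \cite{DeW,DK,FM,Ka}. Whether the global theorem extends to Diophantine translations of $\T^d$ is Question 1 of Fayad-Krikorian \cite{FKr}. KAM theory gives global results when the conjugacy already has a number of derivatives which is large compared with the Diophantine exponent; see \cite{GL} for invariant tori.

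For general $M$ and $G$, the closest result is due to Stolovitch-Zhao \cite[Theorems 1.1 and 1.11]{SZ}. Let $\pi$ be Diophantine with exponent $\tau$, and let $\rho$ be a sufficiently small smooth (resp. analytic) perturbation, of $C^0$ size $\eps$. They obtain a smooth (resp. analytic) conjugacy if $\rho$ can be conjugated arbitrarily close to $\pi$ by maps whose distance to the identity is less than $\eps^{3/4}$ in $C^0$ and less than $\eps^{-3/4}$ in $C^{\widehat R}$, where $\widehat R=20(\tau+n+1)$. Their earlier work, described in \cite[Section 1.4.2]{SZ}, treats small analytic perturbations which are $C^1$ almost conjugate to $\pi$, assuming in addition Diophantine relations and finite-dimensional first cohomology.

Informally, we prove the following.

\begin{thm}
Let finitely many isometries of $M$ satisfy a Diophantine condition. Any smooth (resp. analytic) diffeomorphisms which are simultaneously $C^1$ conjugate to them are simultaneously smoothly (resp. analytically) conjugate to them. With $C^0$ in place of $C^1$, the smooth statement fails for every Diophantine translation of $\T^2$.
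\end{thm}

\subsection{Diophantine condition for an action by isometries}

Fix a finite generating set $\CS$ of $G$. For a vector field $v$, put
$$d_0v=(v-\pi(s)_*v)_{s\in\CS},$$
and let $d_0^*$ be the $L^2$ adjoint of $d_0$. Let $\Delta$ be the Hodge Laplacian on vector fields and $E_\lambda$ the eigenspace of $|\Delta|^{1/2}$ with eigenvalue $\lambda$. Isometries preserve each $E_\lambda$. We use exactly the $d_0$-Diophantine condition of \cite[Definition 1.2]{SZ}.

\begin{defi}\label{def-dio}
The action $\pi$ is {\bf Diophantine} if there are $\sigma>0$ and $\tau\geq0$ such that, for every $\lambda$, the non-zero eigenvalues of $d_0d_0^*$ on $E_\lambda^{\CS}$ are at least $\sigma(1+\lambda)^{-\tau}$.
\end{defi}

For a minimal translation $R_\alpha$ of $\T^d$, this is the usual Diophantine condition on $\alpha$.

\subsection{$C^1$ conjugacy and global rigidity}

Our main result is the following.

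\begin{thm}\label{thm-main}
Let $\pi$ be Diophantine, and let $\rho$ be a $G$-action by smooth (resp. analytic) diffeomorphisms of $M$. If $\rho=h\pi h^{-1}$ for a $C^1$ diffeomorphism $h$, then $\rho=\tilde h\pi\tilde h^{-1}$ for a smooth (resp. analytic) diffeomorphism $\tilde h$, which can be chosen arbitrarily $C^0$ close to $h$.
\end{thm}

Neither $\rho$ nor $h$ is subject to any smallness condition. The hypotheses of \cite[Theorem 1.11]{SZ} yield a $C^1$ conjugacy, by interpolation and the Arzel\`a-Ascoli theorem, so that result is a special case. To our knowledge, Theorem \ref{thm-main} is new even for one translation of $\T^2$.

In general $h$ itself need not be smooth, since non-smooth maps may commute with $\pi$. For minimal actions this does not happen, and we obtain a counterpart of Herman's bounded derivative criterion on the circle \cite{He}.

\begin{thm}\label{thm-min}
Let $\pi$ be Diophantine and minimal. Let $\rho=h\pi h^{-1}$ be a smooth (resp. analytic) action, where $h$ is a homeomorphism. Then $h$ is a smooth (resp. analytic) diffeomorphism if and only if $\sup_{\gamma\in G}\|D\rho(\gamma)\|_{C^0}<\infty$. In particular, this holds if $h$ is bi-Lipschitz.
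\end{thm}

\subsection{H\"older conjugacy and local rigidity}

In the perturbative setting of \cite{SZ}, any positive amount of regularity is enough.

\begin{thm}\label{thm-holder}
Let $\pi$ be Diophantine and $0<\beta\leq1$. There are an integer $m$ and $c,\eps_*>0$ with the following property. Let $\rho=h\pi h^{-1}$ be a smooth (resp. analytic) action, where $h$ is a homeomorphism. Assume that, for some $0<\eps\leq\eps_*$ and all $s\in\CS$,
$$\|\rho(s)\pi(s)^{-1}-\id\|_{C^0}\leq\eps,\qquad \|\rho(s)\pi(s)^{-1}-\id\|_{C^m}\leq\eps^{-1},$$
$$\|h-\id\|_{C^0}\leq c,\qquad \|h\|_{C^\beta}\leq\eps^{-c}.$$
Then $\rho$ is smoothly (resp. analytically) conjugate to $\pi$.
\end{thm}

\subsection{Optimality of the hypotheses}

The statement one would hope for is Theorem \ref{thm-main} with $h$ merely a homeomorphism. It is false, and the answer to \cite[Question 1]{FKr} is negative.

\begin{thm}\label{thm-counter}
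Let $d\geq2$ and let $\alpha\in\T^d$ be Diophantine. There is a homeomorphism $H$ of $\T^d$, arbitrarily $C^0$ close to the identity, such that $f=HR_\alpha H^{-1}$ is a smooth diffeomorphism, while no conjugacy between $f$ and $R_\alpha$ is bi-H\"older. In particular, $f$ is not $C^1$ conjugate to $R_\alpha$.
\end{thm}

In the smooth category the arithmetic hypothesis cannot be weakened either.

\begin{thm}\label{thm-nec}
Suppose that $\pi$ is not Diophantine, and let $R\geq1$ be an integer. There are smooth actions, arbitrarily $C^\infty$ close to $\pi$ on $\CS$, which are $C^R$ conjugate but not smoothly conjugate to $\pi$.
\end{thm}

\begin{remark}
We do not know whether a bi-H\"older conjugacy suffices in Theorem \ref{thm-min}, nor whether $f$ can be made analytic in Theorem \ref{thm-counter}. We do not claim that the Diophantine condition is optimal in the analytic category.
\end{remark}

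\subsection{Idea of proof}

\subsubsection{Rigidity}
A KAM step solves a cohomological equation and loses a power of the truncation frequency, so it needs a very small initial error. For Theorem \ref{thm-main} we instead conjugate by a smoothing of the given conjugacy. The smoothing commutes with $\pi$, so the coboundary of the correction is as small as the current error, even when the correction itself is much larger. No small divisor appears. For any prescribed $q$, one step multiplies the frequency by a constant $\Lambda$ and the error by $\Lambda^{-q}$. The Diophantine condition is used only afterwards, to show that $\rho$ extends to a smooth action of the closure of $\pi(G)$.

A conjugacy of low regularity was used to produce approximate solutions in a perturbative KAM scheme by Kalinin-Sadovskaya-Wang \cite{KSW}, for hyperbolic automorphisms. To pass from smooth to analytic, we borrow from \cite[Section 7]{SZ} the idea of interpolating between a strong estimate on $M$ and a crude one on a Grauert tube.

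\subsubsection{Non-rigidity}
The map $f$ is a limit of smooth conjugates of $R_\alpha$, as in Anosov-Katok \cite{AK}, but $\alpha$ is fixed. Convergence comes from the relation $A^tU^yA^{-t}=U^{e^{-t}y}$ in the affine group. The $j$-th conjugacy equals $A^t$, with $t$ very large, on certain boxes. The next conjugacy changes the dynamics only in these boxes and only by maps $U^y$, so the change is exponentially small. These changes add up along orbits and create a stronger contraction on smaller boxes. A related use of contraction by conjugation appears in \cite{BGH}.

\subsection{Organization of the paper}
Section \ref{sec-prelim} fixes the notation and basic estimates. Section \ref{sec-ex} contains the examples proving Theorems \ref{thm-counter} and \ref{thm-nec}. The smooth cases of Theorems \ref{thm-main} and \ref{thm-min} are proved in Section \ref{sec-smooth}, and that of Theorem \ref{thm-holder} in Section \ref{sec-kam}. Section \ref{sec-anal} deduces the three analytic statements.

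\section{Maps and vector fields on a compact Riemannian manifold}\label{sec-prelim}

\subsection{Equivariant embedding}
Let $K$ be the closure of $\pi(G)$ in the isometry group. It is a compact Lie group, with Haar probability $dk$. Finitely many eigenspaces of the scalar Laplacian define an equivariant embedding of $M$ into a Euclidean space $V$ on which $K$ acts orthogonally. This embedding is analytic if the metric is. We regard $M$ as a submanifold of $V$, with inclusion $\iota$. Self-maps of $M$ and vector fields are then $V$-valued functions.

Let $p$ be the nearest point projection from a tubular neighborhood onto $M$, and $\Pi(x)=Dp(x)$ the orthogonal projection onto $T_xM$. For $w:M\to V$ and $k\in K$, set
$$w^k=k\circ w\circ k^{-1},\qquad \bar w=\int_Kw^k\,dk,\qquad w^s=w^{\pi(s)}.$$
Both $p$ and $\Pi$ are equivariant, and $v^k=k_*v$ for a vector field $v$.

\subsection{Norms and smoothing}
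We write $\|\cdot\|_m$ for the $C^m$ norm, taking the maximum over $\CS$ for tuples, and $\CH^m$ for the Sobolev space. The constants in $\lesssim$ may depend on $M$, $\pi$, $\CS$ and the orders of the norms, and $c$ denotes small positive constants of the same kind. We use the standard inequalities (see \cite[Appendix A]{Ho})
\begin{equation}\label{interp}
\|w\|_l\lesssim\|w\|_0^{1-l/m}\|w\|_m^{l/m}\quad(l\leq m),\qquad
\|ww'\|_m\lesssim\|w\|_m\|w'\|_0+\|w\|_0\|w'\|_m,
\end{equation}
\begin{equation}\label{comp}
\|w\circ\phi\|_m\lesssim\|w\|_m+\|w\|_1\|\phi\|_m,\qquad \|\phi^{-1}\|_m\lesssim\|\phi\|_m.
\end{equation}
In \eqref{comp} the constants also depend on a bound for $\|\phi\|_1$, respectively $\|\phi^{\pm1}\|_1$. For a fixed smooth $\Phi$, we have $\|\Phi\circ w\|_m\lesssim1+\|w\|_m$ when $w$ takes values in a fixed compact subset of the domain of $\Phi$.

Let $\kappa$ be a radial function on $V$ whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Let $\chi$ be an invariant cutoff, supported in the tubular neighborhood and equal to $1$ near $M$. For $N\geq1$ define
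$$S_Nw=\big(\kappa_N*(\chi\cdot w\circ p)\big)\big|_M,\qquad \kappa_N=N^{\dim V}\kappa(N\,\cdot).$$
Then $(S_Nw)^k=S_N(w^k)$ and, for $0\leq l\leq m$,
\begin{equation}\label{smoothing}
\|S_Nw\|_m\lesssim N^{m-l}\|w\|_l,\qquad\|w-S_Nw\|_l\lesssim N^{l-m}\|w\|_m.
\end{equation}
Also $\|w-S_Nw\|_0\lesssim N^{-\beta}\|w\|_{C^\beta}$ for $0<\beta\leq1$.

The map $v\mapsto\bar v$ is the orthogonal projection onto $\ker d_0$. Thus Definition \ref{def-dio} says that $\|d_0v\|^2_{L^2}\geq\sigma(1+\lambda)^{-\tau}\|v-\bar v\|_{L^2}^2$ on $E_\lambda$. For Diophantine $\pi$, fix an integer $b\geq n+\tau/2$. By the Sobolev embedding, every smooth vector field satisfies
\begin{equation}\label{dio}
\|v-\bar v\|_0\lesssim\|d_0v\|_b.
\end{equation}

\subsection{Conjugation of an action}
The {\bf error} of a smooth action $\varrho$ is the tuple $P=(P_s)_{s\in\CS}$ given by $\iota+P_s=\varrho(s)\pi(s)^{-1}$. Its tangential part $Q=\Pi P$ satisfies $\|P-Q\|_0\lesssim\|P\|_0^2$. If $\varrho=\psi\pi\psi^{-1}$ for a homeomorphism $\psi$, we define more generally $\iota+P_k=\psi k\psi^{-1}k^{-1}$ for $k\in K$. Then
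\begin{equation}\label{exact}
\psi-\psi^k=P_k\circ\psi^k.
\end{equation}

For a smooth vector field $v$ with $\|v\|_1\leq c$, the map $\phi_v=p\circ(\iota+v)$ is a diffeomorphism, and $\|\phi_v^{\pm1}-\iota\|_l\lesssim\|v\|_l$ for $l=0,1$.

\begin{lemma}\label{lem-conj}
Let $\phi=\phi_v$, and let $P'$ be the error of $\phi^{-1}\varrho\phi$. Then $\iota+P'_s=\phi^{-1}\circ(\phi+Z_s)$, where
\begin{equation}\label{Z}
Z_s=P_s\circ\phi^s-B_s(v-v^s),\qquad B_s=\int_0^1Dp\big(\iota+tv+(1-t)v^s\big)\,dt.
\end{equation}
Moreover,
\begin{equation}\label{newerror}
\|P'\|_0\lesssim\|Q-d_0v\|_0+\|v\|_0\big(\|P\|_1+\|d_0v\|_0\big)+\|P\|_0^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $\iota+P_s'=\phi^{-1}\circ(\iota+P_s)\circ\phi^s$ and $\phi-\phi^s=B_s(v-v^s)$. This gives the formula, and hence $\|P'_s\|_0\lesssim\|Z_s\|_0$. Now use $\|B_s-\Pi\|_0\lesssim\|v\|_0$ and $\|P_s\circ\phi^s-P_s\|_0\lesssim\|P\|_1\|v\|_0$.
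\end{proof}

\section{Examples of non-rigidity}\label{sec-ex}

We first prove Theorem \ref{thm-counter}. A homeomorphism commuting with a minimal translation is a translation. It is therefore enough to find $H$, close to the identity, such that $HR_\alpha H^{-1}$ is a smooth diffeomorphism and $H^{-1}$ is not H\"older. Taking the product of $H$ with the identity of $\T^{d-2}$, we may assume that $d=2$.

Write $\alpha=(\alpha_1,\alpha_2)$ and use coordinates $(\theta,z)$ on $\T^2$. All conjugacies will preserve $\theta$. A diffeomorphism $X$ of $\R$ supported near $0$ is also regarded as a diffeomorphism of $\T$. Its translate by $x$ is
$$X^{[x]}(z)=X(z-x)+x.$$

\subsection{An action of the affine group on an interval}
We use the flattening of Muller and Tsuboi (see \cite{Ts}). Let $\xi:(-1,1)\to\R$ be an odd increasing diffeomorphism with $\xi(x)=x$ for $|x|\leq\frac12$ and $\xi(x)=\exp\exp\frac1{1-x}$ near $1$. The functions $1/\xi'$ and $W=\xi/\xi'$ are flat at $\pm1$. Hence
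$$U^y=\xi^{-1}\circ(\xi+y),\qquad A^t=\xi^{-1}\circ(e^{-t}\xi),$$
extended by the identity, are smooth flows on $\R$. They satisfy $A^tU^yA^{-t}=U^{e^{-t}y}$.

\begin{lemma}\label{lem-lip}
For $t\geq0$, the Lipschitz constant of $A^t$ is at most $C(1+t)^2$.
\end{lemma}

\begin{proof}
For $0<|x|<1$ we have $(A^t)'(x)=e^{-t}\xi'(x)/\xi'(A^tx)=W(A^tx)/W(x)$. The first expression is bounded on compact subsets of $(-1,1)$, uniformly in $t$. Near $1$, use the coordinate $y=\log\xi(x)\geq y_0$. There $W=1/(y\log^2y)$ and the flow is $y\mapsto y-t$. If $y\geq2(t+y_0)$, the second expression is bounded. Otherwise it is at most $Cy\log^2y\leq C(1+t)^2$. The other end is symmetric.
\end{proof}

Define
$$T_j=2^{2^jj!}=T_{j-1}^{2j},\quad\lambda_j=T_{j-1}^2,\quad\ell_j=T_{j-1}^{-10},\quad e_j=T_{j-1}^{-j},\quad n_j=\lambda_j/e_j.$$
The construction starts at a large index $j_0$. Constants $C$ and $C_r$ do not depend on $j$ or $j_0$. The rescaled flows
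$$U_j^y(z)=\ell_jU^{y/\ell_j}(z/\ell_j),\qquad A_j^t(z)=\ell_jA^t(z/\ell_j)$$
are supported in $J_j=[-\ell_j,\ell_j]$ and satisfy
\begin{equation}\label{affine}
A_j^tU_j^yA_j^{-t}=U_j^{e^{-t}y}.
\end{equation}
Also $U_j^y(z)=z+y$ whenever $z$ and $z+y$ lie in $\frac12J_j$.

Let $Y_j$ equal $(A_i^{e_i})^{[3\ell_i]}$ on $[2\ell_i,4\ell_i]$ for each $i>j$, and the identity elsewhere. It contains a weak copy of every later contraction. It is the time-one map of a vector field whose $i$-th piece has $C^r$ norm at most $C_re_i\ell_i^{1-r}$, and this tends to $0$ as $i\to\infty$. So $Y_j$ is smooth and supported in $[0,4\ell_{j+1}]$, and $\|Y_j^{\pm1}\|_r\leq C_r$. The vector field has $C^1$ norm at most $Ce_{j+1}\leq C/n_j$. Hence
\begin{equation}\label{Ypowers}
\mathrm{Lip}(Y_j^i)\leq C\qquad\text{for }|i|\leq n_j.
\end{equation}

\subsection{Generating the next contraction}
For $|x|,|x'|\leq\ell_{j-1}/4$, put
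\begin{equation}\label{Theta}
\Theta(x,x')=U_{j-1}^{x}\circ\big(Y_{j-1}U_{j-1}^{x'-x}Y_{j-1}^{-1}\big)\circ U_{j-1}^{-x'}
=Y_{j-1}^{[x]}\circ\big(Y_{j-1}^{[x']}\big)^{-1}.
\end{equation}
The second equality holds because $U_{j-1}^x$ and $U_{j-1}^{x'}$ are translations on the support of $Y_{j-1}$. In particular $\Theta(x,x)=\id$ and $\Theta(x,x')^{-1}=\Theta(x',x)$. Define
$$\Theta_0=\Theta(5\ell_j,0),\qquad\Theta_l=\Theta\big(-3\ell_j,\,5\lceil le_j\rceil\ell_j\big),\quad1\leq l\leq n_j.$$
All the arguments have modulus at most $5\lambda_j\ell_j\leq1/T_{j-1}$, and $1/T_{j-1}\leq\ell_{j-1}/8$.

\begin{lemma}\label{lem-word}
On $J_j$ we have $\Theta_0=Y_j^{-1}$ and $\Theta_{n_j}\cdots\Theta_1=A_j^{\lambda_j}$. Each product $\Theta_l\cdots\Theta_1$ has Lipschitz constant at most $C\lambda_j^2$.
\end{lemma}

\begin{proof}
The map $Y_{j-1}$ equals $Y_j$ on $J_j$. The map $Y_{j-1}^{[-3\ell_j]}$ is supported in $[-3\ell_j,\ell_j]$ and equals $A_j^{e_j}$ on $J_j$. The maps $Y_{j-1}^{[5i\ell_j]}$, $1\leq i\leq\lambda_j$, have disjoint supports to the right of this interval, and each occurs in $1/e_j$ of the $\Theta_l$ with $l\geq1$. This proves the first assertion.

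It also shows that $\Theta_l\cdots\Theta_1$ consists of the following pieces, with disjoint supports: $A_j^{le_j}$, translates of $A_j^{-t}$ with $0\leq t\leq1$, and translates of $Y_j^i$ with $|i|\leq n_j$. Apply Lemma \ref{lem-lip} and \eqref{Ypowers}.
\end{proof}

Let $\mathcal W$ be the list $\Theta_1,\dots,\Theta_{n_j},\Theta_{n_j}^{-1},\dots,\Theta_1^{-1}$. The {\bf word of level $j$} is the list of $6n_j+2$ letters
$$\mathcal W,\ \Theta_0,\ \mathcal W,\ \Theta_0^{-1},\ \mathcal W.$$
Letters are applied in this order, each new one being composed on the left. The total product is the identity. Just after the three occurrences of $\Theta_{n_j}$, the partial product restricted to $J_j$ is, respectively,
\begin{equation}\label{states}
A_j^{\lambda_j},\qquad A_j^{\lambda_j}Y_j^{-1},\qquad A_j^{\lambda_j}.
\end{equation}

\subsection{Construction of the conjugacies}
Since $\alpha_1$ is Diophantine, there is $a\geq1$ such that $w_j=T_j^{-a}$ satisfies
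\begin{equation}\label{sep}
\mathrm{dist}(i\alpha_1,\Z)>4w_j\qquad\text{for }0<i\leq T_j.
\end{equation}
Put $I_j=[-w_j,w_j]$. The intervals $I_j+i\alpha_1$, $0\leq i\leq T_j$, are disjoint. We spread the word of level $j$ along this tower.

\smallskip\noindent{\it Times.}
By the pigeonhole principle, at least $cT_jw_{j-1}^2=cT_{j-1}^{2j-2a}$ integers $t\in[0,T_j/2]$ are such that both $t\alpha_1$ and $t\alpha_2$ lie within $w_{j-1}/8$ of $\Z$. This number exceeds $6n_j+2$, since $n_j=T_{j-1}^{j+2}$. Assign such times, in increasing order, to the letters. By \eqref{sep} they differ by more than $T_{j-1}$. For each of them,
\begin{equation}\label{return}
I_j+t\alpha_1\subset\tfrac14I_{j-1},\qquad t\alpha_2\equiv\beta_t\pmod 1,\qquad|\beta_t|\leq1/T_{j-1}.
\end{equation}
Inductively, level $j-1$ has three {\bf marked times} $1\leq i_1<i_2<i_3\leq T_{j-1}$. For level $j_0-1$ we take $1,2,3$.

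\smallskip\noindent{\it Cutoffs.}
By rescaling two fixed bump functions, choose $\chi_*,\tilde\chi:I_j\to[0,1]$ as follows: $\chi_*$ equals $1$ on $\frac14I_j$ and is supported in $\frac12I_j$, while $\tilde\chi$ equals $1$ on $\frac12I_j$ and vanishes near $\partial I_j$. Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
$$\chi_l=\zeta\big((n_j+1)\chi_*-l\big),\qquad0\leq l\leq n_j.$$
Each $\chi_l$ equals $1$ on $\frac14I_j$ and is supported in $\frac12I_j$. For fixed $\theta$, the sequence $(\chi_l(\theta))_l$ consists of ones, then at most one value in $(0,1)$, then zeros. All these cutoffs have $C^r$ norm at most $T_j^{C_r}$.

\smallskip\noindent{\it Factors.}
Consider a letter $\Theta(x,x')=\Theta_l^{\pm1}$ with assigned time $t$. For $\theta\in I_j$ put
$$y=\chi_l(\theta)x+\tilde\chi(\theta)\beta_t,\qquad y'=\chi_l(\theta)x'+\tilde\chi(\theta)\beta_t.$$
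To the times $t+i_1$, $t+i_2$, $t+i_3$ we attach, respectively, the {\bf factors}
\begin{equation}\label{factors}
\big(U_{j-1}^{-y'}\big)^{[-\beta_t]},\qquad\big(Y_{j-1}U_{j-1}^{y'-y}Y_{j-1}^{-1}\big)^{[-\beta_t]},\qquad\big(U_{j-1}^{y}\big)^{[-\beta_t]}.
\end{equation}
Their product is
\begin{equation}\label{cutletter}
\Theta(y,y')^{[-\beta_t]}=\Theta\big(\chi_l(\theta)x,\chi_l(\theta)x'\big).
\end{equation}
Indeed, this follows from \eqref{Theta} where $\tilde\chi=1$. Elsewhere $\chi_l=0$, and both sides are the identity.

Let $g_{j,i}(\theta)$ be the ordered product of the factors attached to times $\leq i$. The right side of \eqref{cutletter} does not depend on $t$, so inverse letters still cancel. Thus $g_{j,0}=g_{j,T_j}=\id$. Also $g_{j,i}(\theta)=\id$ near $\partial I_j$. We define a smooth diffeomorphism of $\T^2$ by
$$\Gamma_j(\theta+i\alpha_1,z)=\big(\theta+i\alpha_1,\ g_{j,i}(\theta)^{[i\alpha_2]}(z)\big),\qquad\theta\in I_j,\quad0\leq i\leq T_j,$$
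and $\Gamma_j=\id$ elsewhere. The marked times of level $j$ are those at which the three occurrences of $\Theta_{n_j}$ are completed. At these times, for $\theta\in\frac14I_j$, the restriction of $g_{j,i}(\theta)$ to $J_j$ is given by \eqref{states}.

Put $H_j=\Gamma_{j_0}\circ\cdots\circ\Gamma_j$ and $H_{j_0-1}=\id$.

\begin{lemma}\label{lem-tower}
For $j\geq j_0$ and $r\geq1$, the following hold.
\begin{enumerate}
\item[(i)] $\Gamma_j$ moves points by at most $C/T_{j-1}$, and $H_j$ is $\lambda_j^3$-Lipschitz in $z$.
\item[(ii)] $\|H_j^{\pm1}\|_r\leq\exp(C_rT_j\log T_j)$.
\item[(iii)] The map $\Xi_j=\Gamma_j\big(\Gamma_{j+1}R_\alpha\Gamma_{j+1}^{-1}R_\alpha^{-1}\big)\Gamma_j^{-1}$ satisfies $\|\Xi_j-\id\|_r\leq T_{j+1}^{C_r}e^{-\lambda_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After cancellation, $g_{j,i}(\theta)$ is obtained by applying in turn: possibly $\Theta_0$; a possibly empty product $\Theta_l\cdots\Theta_1$; at most one map \eqref{cutletter} with cutoff in $(0,1)$; and at most two factors. All the maps \eqref{cutletter} are supported in one interval of length $C/T_{j-1}$. Each factor moves points by at most $C/T_{j-1}$, since $|y|,|y'|\leq2/T_{j-1}$. Single letters and factors have bounded Lipschitz constants. By Lemma \ref{lem-word}, $\Gamma_j$ is therefore $C\lambda_j^2$-Lipschitz in $z$. Finally, $\prod_{i=j_0}^jC\lambda_i^2\leq\lambda_j^3$ when $j_0$ is large.

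(ii) As a map of $(\theta,z)$, each factor and its inverse have $C^r$ norm at most $T_j^{C_r}$. Locally, $H_j$ is a composition of at most $2T_j$ translated factors of levels $\leq j$. Compose them one at a time on the right, using $\|F\circ F'\|_r\leq C_r\|F\|_r(1+\|F'\|_r)^r$.

(iii) Over $\theta+i\alpha_1$, with $\theta\in I_{j+1}$ and $1\leq i\leq T_{j+1}$, the commutator $\Gamma_{j+1}R_\alpha\Gamma_{j+1}^{-1}R_\alpha^{-1}$ acts on the fiber by
$$\big(g_{j+1,i}(\theta)\,g_{j+1,i-1}(\theta)^{-1}\big)^{[i\alpha_2]}.$$
Elsewhere it is the identity. So it is non-trivial only when $i=t+i'$, where $t$ is an assigned time of level $j+1$ and $i'$ is a marked time of level $j$. By \eqref{return} and \eqref{factors}, it is then the translate by $i'\alpha_2$ of
$$U_j^{-y'},\qquad Y_jU_j^{y'-y}Y_j^{-1},\qquad\text{or}\qquad U_j^{y},$$
according as $i'$ is the first, second or third marked time. These maps are supported in $J_j$. On the same fiber, $\Gamma_j$ is the translate by $i'\alpha_2$ of $g_{j,i'}(\theta+t\alpha_1)$, and $\theta+t\alpha_1\in\frac14I_j$. By \eqref{states} and \eqref{affine}, $\Xi_j$ acts on this fiber by the same translate of
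$$U_j^{e^{-\lambda_j}y''(\theta)},\qquad y''\in\{-y',\ y'-y,\ y\}.$$
Now $U_j^y(z)-z=y\,\Psi(y/\ell_j,z/\ell_j)$ for a fixed smooth function $\Psi$, and $\|y''\|_r\leq T_{j+1}^{C_r}$. The estimate follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-counter}}
By Lemma \ref{lem-tower}(i),
$$d_{C^0}(H_{j+1},H_j)\leq C\lambda_j^3/T_j=CT_{j-1}^{6-2j},\qquad d_{C^0}(H_{j+1}^{-1},H_j^{-1})\leq C/T_j.$$
Hence $H_j$ converges to a homeomorphism $H$, which is as close to the identity as we wish if $j_0$ is large.

Let $f_j=H_jR_\alpha H_j^{-1}$. Then $f_{j+1}=F_j\circ f_j$ with $F_j=H_{j-1}\Xi_jH_{j-1}^{-1}$. By Lemma \ref{lem-tower}(ii) and (iii),
$$\|F_j-\id\|_r\leq\exp\big(C_rT_{j-1}\log T_{j-1}+C_r\log T_{j+1}-T_{j-1}^2\big).$$
This is summable for each $r$, because $\log T_{j+1}=4j(j+1)\log T_{j-1}$. By the chain rule the $f_j$ are bounded in $C^1$, with Jacobians bounded below. Then \eqref{comp} gives $\|f_{j+1}-f_j\|_r\lesssim\|F_j-\id\|_r\|f_j\|_r$. So $f_j$ converges in every $C^r$, and its limit $f=HR_\alpha H^{-1}$ is a smooth diffeomorphism.

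Finally, let $i$ be the first marked time of level $j$, and consider the vertical segment $\{i\alpha_1\}\times(i\alpha_2+\frac14J_j)$. Its length is $\ell_j/2=\lambda_j^{-5}/2$. The map $H_j^{-1}H$ moves points by at most $C/T_j\leq\ell_j/4$, so it sends this segment into $\{i\alpha_1\}\times(i\alpha_2+\frac12J_j)$. There $\Gamma_j$ is a homothety of ratio $e^{-\lambda_j}$. The image of the segment under $H$ thus has length at most $\lambda_j^3e^{-\lambda_j}$. As $j$ is arbitrary, $H^{-1}$ is not H\"older. \qed

\subsection{Non-Diophantine actions: proof of Theorem \ref{thm-nec}}
We return to a general $M$. As $\pi$ is not Diophantine, there is a sequence of eigenvalues $\lambda\to\infty$ and of fields $y\in E_\lambda$ with $\|y\|_{L^2}=1$, $\bar y=0$ and $\|d_0y\|_{L^2}=O(\lambda^{-q})$ for every $q$. On $E_\lambda$ we have $\|\cdot\|_l\lesssim\lambda^{l+n}\|\cdot\|_{L^2}$. Put $a=R+2n+2$, $v=\lambda^{-a}y$, $\phi=\phi_v$ and $\iota+P_k=\phi k\phi^{-1}k^{-1}$. Along the sequence, $\phi\to\id$ in $C^R$.

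By \eqref{exact}, $\|P_s\|_0\lesssim\|d_0v\|_0$ decays faster than any power of $\lambda$, while each $\|P_s\|_l$ grows at most polynomially. By interpolation, $\phi\pi(\gamma)\phi^{-1}\to\pi(\gamma)$ in $C^\infty$ for $\gamma\in\CS$, and hence for each $\gamma\in G$.

On the other hand, \eqref{exact} gives $P_k=v-v^k+O(\|v\|_0\|v\|_1)$ in $C^0$, and $\|v\|_0\|v\|_1=o(\lambda^{-a})$. Fix an even integer $l>a$. Since $\bar v=0$, for large $\lambda$,
$$\tfrac12\lambda^{-a}\leq\Big\langle\Pi\int_KP_k\,dk,\ y\Big\rangle_{L^2}\lesssim\lambda^{-l}\sup_{k\in K}\|P_k\|_l.$$
As $\pi(G)$ is dense in $K$, it follows that $\sup_{\gamma\in G}\|\phi\pi(\gamma)\phi^{-1}\|_l\to\infty$. These properties persist after conjugation by a fixed smooth diffeomorphism.

Fix a small $\eps>0$ and an integer $r\geq l$. Set $h_0=\id$, and inductively $h_j=h_{j-1}\circ\phi$ and $\rho_j=h_j\pi h_j^{-1}$. Here $\phi$ is chosen so far along the sequence that:
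\begin{itemize}
\item $\|h_j-h_{j-1}\|_R\leq2^{-j}\eps$;
\item $\|\rho_j(\gamma)-\rho_{j-1}(\gamma)\|_{r+j}\leq2^{-j}\eps$ for $\gamma\in\CS\cup\{\gamma_1,\dots,\gamma_{j-1}\}$;
\item $\|\rho_j(\gamma_j)\|_l\geq j$ for some $\gamma_j\in G$.
\end{itemize}
The limit action $\rho$ is smooth, $\eps$-close to $\pi$ in $C^r$ on $\CS$, and $C^R$ conjugate to $\pi$. The set $\rho(G)$ is unbounded in $C^l$, so there is no smooth conjugacy. \qed

\section{Smooth iteration scheme}\label{sec-smooth}

The following notion covers the conjugacies of both Theorem \ref{thm-main} and Theorem \ref{thm-min}.

\begin{defi}
A homeomorphism $h$ of $M$ is {\bf regularizable} if there are smooth diffeomorphisms $a_N$, defined for large $N$, such that
$$\|a_N^{\pm1}\|_1=O(1),\qquad\|h-a_N\|_0=o(N^{-1}),\qquad\|a_N\|_m=o(N^{m-1})\quad\text{for all }m\geq2.$$
\end{defi}

A $C^1$ diffeomorphism is regularizable, with $a_N=p\circ S_Nh$. Indeed, by \eqref{smoothing} and the density of smooth functions in $C^1$, the quantities $N\|h-S_Nh\|_0$, $\|h-S_Nh\|_1$ and $N^{1-m}\|S_Nh\|_m$ tend to $0$. So the smooth case of Theorem \ref{thm-main} follows from the next proposition.

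\begin{prop}\label{prop-reg}
Let $\pi$ be Diophantine and let $\rho=h\pi h^{-1}$ be a smooth action, with $h$ regularizable. Then there are smooth conjugacies arbitrarily $C^0$ close to $h$.
\end{prop}

\subsection{One step}

\begin{lemma}\label{lem-step}
Let $m\geq2$ and $N\geq1$. Let $\varrho=\psi\pi\psi^{-1}$ be a smooth action with error $P$, where $\psi=\iota+u$ is a homeomorphism. Assume that $N\|u\|_0\leq c$ and $\|P\|_m\leq N^{m-1}$. Put
$$v=\Pi S_Nu,\qquad\phi=\phi_v,\qquad\iota+u'=\phi^{-1}\circ\psi,$$
and let $P'$ be the error of $\phi^{-1}\varrho\phi$. Then, for $l\geq1$,
\begin{align}
\|\phi^{\pm1}\|_l&\lesssim1+N^l\|u\|_0,\qquad\|d_0v\|_l\lesssim N^l\|P\|_0,\label{st1}\\
\|u'\|_0&\lesssim\|u-S_Nu\|_0+\|u\|_0^2,\label{st2}\\
\|P'\|_0&\lesssim\|u\|_0\|P\|_1+N^{-m}\|P\|_m,\label{st3}\\
\|P'\|_m&\lesssim\|P\|_m+N^m\|P\|_0.\label{st4}
\end{align}
\end{lemma}

\begin{proof}
We have $\|v\|_l\lesssim N^l\|u\|_0$. So $\phi$ is a diffeomorphism and satisfies \eqref{st1}. By \eqref{exact} and equivariance, $\|P\|_0\leq2\|u\|_0$ and
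\begin{equation}\label{key}
v-v^s=\Pi S_N(P_s\circ\psi^s).
\end{equation}
This gives the bound on $d_0v$, also for $l=0$. Next, $\|u'\|_0\lesssim\|\psi-\phi\|_0\lesssim\|u-v\|_0$ and $\|u-\Pi u\|_0\lesssim\|u\|_0^2$, whence \eqref{st2}. By \eqref{key},
$$\|Q-d_0v\|_0\lesssim\|P-S_NP\|_0+\|P\|_1\|u\|_0,$$
so \eqref{st3} follows from \eqref{newerror}.

For \eqref{st4}, put $[w]=\|w\|_0+N^{-m}\|w\|_m$. By \eqref{interp}, $\|w\|_1\lesssim N[w]$ and $[ww']\lesssim[w][w']$. By \eqref{comp}, $[w\circ\xi]\lesssim[w]$ for every map $\xi:M\to M$ with
\begin{equation}\label{tame}
\|\xi\|_1\lesssim1,\qquad\|\xi\|_m\lesssim N^{m-1}.
\end{equation}
In \eqref{Z}, the map $\phi^s$ satisfies \eqref{tame}, $[B_s]\lesssim1$ and $[v-v^s]\lesssim\|P\|_0$. Hence $[Z_s]\lesssim[P]\lesssim1/N$. Also $\|Z_s\|_0\lesssim\|u\|_0$ is small. So the maps $\xi_t=p\circ(\phi+tZ_s)$, $0\leq t\leq1$, are defined and satisfy \eqref{tame}. Regard $J=D\phi^{-1}\,\Pi$ as a matrix-valued function on $M$. By \eqref{st1} with $l=m+1$, we have $[J]\lesssim1$. Since
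$$P'_s=\phi^{-1}\circ\xi_1-\phi^{-1}\circ\xi_0=\int_0^1(J\circ\xi_t)\,Dp(\phi+tZ_s)\,Z_s\,dt,$$
we get $[P']\lesssim[P]$, which is \eqref{st4}.
\end{proof}

\subsection{Iteration}
The next lemma does not use the Diophantine condition.

\begin{lemma}\label{lem-iter}
Let $\rho=h\pi h^{-1}$ be a smooth action, with $h$ regularizable. Let $q\geq1$ be an integer and $m=2q+2$. There are $A,\Lambda,N_0>1$ such that the following holds, with
$$\delta=\Lambda^{-q-1},\qquad N_j=\Lambda^jN_0,\qquad\eps_j=\Lambda^{-qj}N_0^{-1}.$$
Set $h_0=a_{N_0}$, $\iota+u_j=h_j^{-1}\circ h$, $v_j=\Pi S_{N_j}u_j$ and $h_{j+1}=h_j\circ\phi_{v_j}$. Then all the $h_j$ are smooth diffeomorphisms, and the errors $P^{(j)}$ of $h_j^{-1}\rho h_j$ satisfy
\begin{gather}
\|P^{(j)}\|_0\leq\eps_j,\qquad\|P^{(j)}\|_m\leq\delta\eps_jN_j^m,\label{it1}\\
\|u_j\|_0\leq\delta/N_j,\qquad\|h_j\|_m\leq\Lambda^{-2}\delta N_j^{m-1},\qquad\|h_j^{\pm1}\|_1\leq A.\label{it2}
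\end{gather}
\end{lemma}

\begin{proof}
Choose $A$ and $\eta>0$ such that every self-map of $M$ within $C^1$ distance $\eta$ of some $a_N$ is a diffeomorphism which, together with its inverse, has $C^1$ norm at most $A$. Implicit constants in this proof may depend on $A$, $m$ and $\rho$, but not on $\Lambda$, $N_0$ or $j$. We take $\Lambda$ large compared with all of them. We then take $N_0\geq\Lambda^2/\delta$ such that
\begin{equation}\label{aN}
\|h-a_N\|_0\leq\Lambda^{-2}\delta/N,\qquad\|a_N\|_m\leq\Lambda^{-2}\delta N^{m-1}\qquad(N\geq N_0).
\end{equation}

For $j=0$ we have $\|P^{(0)}\|_0\leq2\|u_0\|_0\lesssim\|h-a_{N_0}\|_0$, and $\|P^{(0)}\|_m\lesssim\|a_{N_0}\|_m$ by \eqref{comp}. So \eqref{it1} and \eqref{it2} follow from \eqref{aN}.

Assume them for $j$. Since $\eps_jN_j\leq1$, Lemma \ref{lem-step} applies with $N=N_j$. By interpolation, $\|P^{(j)}\|_1\lesssim\eps_jN_j$. Hence \eqref{st3} and \eqref{st4} give
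$$\|P^{(j+1)}\|_0\lesssim\delta\eps_j=\Lambda^{-1}\eps_{j+1},\qquad\|P^{(j+1)}\|_m\lesssim\eps_jN_j^m=\Lambda^{-1}\delta\eps_{j+1}N_{j+1}^m.$$
The factor $\Lambda^{-1}$ absorbs the constants, and \eqref{it1} holds for $j+1$.

To estimate $u_{j+1}$, compare $u_j$ with the smooth function $\tilde u=h_j^{-1}\circ a_{N_j}-\iota$. By \eqref{aN}, \eqref{it2} and \eqref{comp},
$$\|u_j-S_{N_j}u_j\|_0\lesssim\|u_j-\tilde u\|_0+N_j^{-m}\|\tilde u\|_m\lesssim\Lambda^{-2}\delta/N_j.$$
So $\|u_{j+1}\|_0\lesssim\Lambda^{-1}\delta/N_{j+1}$ by \eqref{st2}. Since $m\geq4$, \eqref{st1} and \eqref{comp} give
$$\|h_{j+1}\|_m\lesssim\delta N_j^{m-1}\leq\Lambda^{-3}\delta N_{j+1}^{m-1}.$$
This proves the first two bounds in \eqref{it2} for $j+1$.

Finally, $\|h_{j+1}\|_1\lesssim1$, so $\|h_{j+1}-h\|_0\lesssim\|u_{j+1}\|_0$. The difference $h_{j+1}-a_{N_{j+1}}$ therefore has $C^0$ norm $\lesssim\delta/N_{j+1}$ and $C^m$ norm $\lesssim\delta N_{j+1}^{m-1}$. By interpolation its $C^1$ norm is $\lesssim\delta$, and so is less than $\eta$. This proves the last bound.
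\end{proof}

\subsection{Convergence: proof of Proposition \ref{prop-reg}}
The $h_j$ tend uniformly to $h$, so they need not converge smoothly. We show instead that the conjugated actions of $K$ converge. Put $\rho_\infty(k)=hkh^{-1}$ and $\rho_j(k)=h_jkh_j^{-1}$ for $k\in K$. Then $\rho_j(k)\to\rho_\infty(k)$ in $C^0$.

Fix $l\geq1$ and apply Lemma \ref{lem-iter} with $q=b+2l+4$. By \eqref{dio} and \eqref{st1}, uniformly in $k$,
$$\|\rho_{j+1}(k)-\rho_j(k)\|_0\lesssim\|v_j-v_j^k\|_0\leq2\|v_j-\bar v_j\|_0\lesssim N_j^b\eps_j=O(N_j^{b-q}).$$
Also $\|\rho_j(k)\|_m=O(N_j^m)$. As $l\leq m/2$, interpolation gives
\begin{equation}\label{conv}
\|\rho_{j+1}(k)-\rho_j(k)\|_l=O\big(N_j^{l-(q-b)/2}\big)=O(N_j^{-2}).
\end{equation}
So the maps $\rho_\infty(k)$ are bounded in $C^l$. They do not depend on $l$. Hence they are smooth and bounded in every $C^l$.

Now fix one of these sequences $(h_j)$ and consider the smooth functions
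$$\Phi_j=\int_Kk^{-1}\circ h_j^{-1}\circ\rho_\infty(k)\,dk.$$
They satisfy $\Phi_j\circ\rho_\infty(k)=k\circ\Phi_j$. If $\rho_\infty$ is replaced by $\rho_j$, the integrand becomes $h_j^{-1}$. By \eqref{it2} and interpolation, $\|h_j^{-1}\|_2=O(N_j)$. So \eqref{conv} gives $\|\Phi_j-h_j^{-1}\|_1=O(N_j^{-1})$. Thus $p\circ\Phi_j\circ h_j\to\id$ in $C^1$. For large $j$, the map $p\circ\Phi_j$ is a smooth diffeomorphism, and its inverse is the required conjugacy. \qed

\subsection{Minimal actions: proof of Theorem \ref{thm-min} in the smooth case}
The bound on derivatives is clearly necessary. Assume that it holds. Minimality means that $K$ is transitive, so every homeomorphism commuting with $K$ is a smooth (resp. analytic) diffeomorphism. By Proposition \ref{prop-reg}, it suffices to show that $h$ is regularizable.

\smallskip\noindent{\it Step 1: $h$ is bi-Lipschitz.}
The distance $d'(x,y)=\sup_{k}d(hkx,hky)$ is $K$-invariant and comparable to $d(hx,hy)$. Fix $x$ and a complement of its isotropy algebra in the Lie algebra of $K$. On this complement, $X\mapsto\exp(X)x$ is a chart for $|X|\leq2c$. If $0<|X|\leq c$, choose an integer $i$ with $c\leq i|X|\leq2c$. Then
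$$1\lesssim d'(x,\exp(iX)x)\leq i\,d'(x,\exp(X)x).$$
Hence $d\lesssim d'$, and $h^{-1}$ is Lipschitz. By Rademacher's theorem and the area formula, $h^{-1}$ has an invertible derivative at some point $hx_0$. So $d'(x_0,\cdot)\lesssim d(x_0,\cdot)$, and $d'\lesssim d$ by transitivity.

\smallskip\noindent{\it Step 2: $\rho$ preserves a continuous Riemannian metric $g'$.}
This is a known fact about bounded cocycles (compare \cite{CNP}); we recall a proof. The group acts on the bundle of inner products on $TM$ with relatively compact orbits. The fibers are symmetric spaces of non-positive curvature, and the action is isometric between fibers. Take a minimal compact invariant subset. It is distal, because $\rho$ is equicontinuous. Factor maps of minimal distal flows are open \cite[Chapter 7]{Au}, so the fibers of this subset vary continuously over $M$. Their circumcenters define $g'$.

\smallskip\noindent{\it Step 3: $h$ is regularizable.}
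The bounded measurable metric $h^*g'$ is invariant under $\pi(G)$, and hence under $K$. By transitivity it agrees almost everywhere with a smooth metric. Thus $Dh$ is almost everywhere an isometry between two continuous metrics.

Let $x_i\to x$ in $M$ and $N_i\to\infty$. In charts, the maps $N_i\big(h(x_i+\cdot/N_i)-h(x_i)\big)$ converge locally uniformly, along a subsequence, to an isometry between Euclidean spaces fixing $0$. Such an isometry is linear. Hence the same rescalings of $\chi\cdot h\circ p$ in $V$, which are uniformly Lipschitz, converge to a linear map $\mathcal L$ sending $T_xM$ isomorphically onto $T_{hx}M$. Their convolutions with $\kappa$ converge locally, with all derivatives, to $\kappa*\mathcal L=\mathcal L$.

Since the sequences were arbitrary, $a_N=p\circ S_Nh$ satisfies $\|h-a_N\|_0=o(N^{-1})$ and $\|a_N\|_m=o(N^{m-1})$ for $m\geq2$, and $(Da_N)^{\pm1}$ are uniformly bounded for large $N$. So $a_N$ is a covering map. It is homotopic to the homeomorphism $h$, and is therefore a diffeomorphism. \qed

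\section{KAM scheme for a H\"older conjugacy}\label{sec-kam}

From now on $\pi$ is Diophantine. Fix $0<\beta\leq1$ and set
$$\nu=\frac{\beta}{b+\beta},\qquad\mu=\frac{\nu}{8(n+\tau+1)},\qquad m=n+\lceil3/\mu\rceil.$$
Let $\varrho=\psi\pi\psi^{-1}$ be a smooth action whose error satisfies $\|P\|_0\leq1$. We assume that $\psi=\iota+u$ is a homeomorphism with $\|u\|_0\leq c$ and $\|\psi\|_{C^\beta}\leq H$, where $H\geq1$.

\subsection{The obstruction}

\begin{lemma}\label{lem-obs}
The $L^2$ distance from $Q$ to the image of $d_0$ is $\lesssim H\|P\|_1\|P\|_0^\nu$.
\end{lemma}

\begin{proof}
We may assume $P\neq0$. Let $\omega=\sup_k\|P_k\|_0=\sup_k\|\psi-\psi^k\|_0$ and $y=\Pi u$. Near $x$, the manifold $M$ is a graph over $T_xM$. Hence $\omega\lesssim\sup_k\|y-y^k\|_0\leq2\|y-\bar y\|_0$. By \eqref{exact}, $\|d_0y\|_0\leq\|P\|_0$. Apply \eqref{dio} to $\Pi S_Ny$ with $N=\|P\|_0^{-1/(b+\beta)}$. This gives
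$$\omega\lesssim HN^{-\beta}+N^b\|P\|_0\lesssim H\|P\|_0^\nu.$$
Next, $P_{\pi(s)k}=(P_k)^s+P_s\circ(\iota+(P_k)^s)=(P_k)^s+P_s+O(\omega\|P\|_1)$. Integrating over $k$ and applying $\Pi$, we find that $z=\Pi\int_KP_k\,dk$ satisfies $\|Q-d_0z\|_0\lesssim\omega\|P\|_1$.
\end{proof}

\subsection{Construction of the conjugacy}
We solve the cohomological equation by finite averages, which will also make sense on complex neighborhoods. Put $\vartheta=1/(4\#\CS)$ and
$$\mathcal A=1-\vartheta d_0^*d_0=\tfrac12+\vartheta\sum_{s\in\CS}\big(\pi(s)_*+\pi(s)_*^{-1}\big).$$
This is a convex combination of elements of $K$. Given $N\geq1$, define
\begin{equation}\label{v}
L=\lceil N^{\tau+1}\rceil,\qquad v=\vartheta\sum_{i=0}^{L-1}\mathcal A^id_0^*Q.
\end{equation}
Then $\|v\|_l\lesssim L\|P\|_l$ for all $l$. Let $Q_{>N}$ be the component of $Q$ in $\bigoplus_{\lambda>N}E_\lambda^\CS$.

\begin{lemma}\label{lem-kam}
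If $L\|P\|_1\leq c$, the error $P'$ of $\phi_v^{-1}\varrho\phi_v$ satisfies $\|P'\|_m\lesssim1+L\|P\|_m$ and
\begin{equation}\label{kam}
\|P'\|_0\lesssim N^nH\|P\|_1\|P\|_0^\nu+L^2\|P\|_1\|P\|_0+N^ne^{-cN}+\|Q_{>N}\|_{\CH^n}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{comp}. We have $Q-d_0v=\mathcal B^LQ$, where $\mathcal B=1-\vartheta d_0d_0^*$ preserves each $E_\lambda^\CS$ and $0\leq\mathcal B\leq1$. For $\lambda\leq N$, the norm of $\mathcal B^L$ on $d_0E_\lambda$ is at most $e^{-cN}$, by Definition \ref{def-dio}. The component of $Q$ orthogonal to the image of $d_0$ is bounded by Lemma \ref{lem-obs}. Therefore
$$\|Q-d_0v\|_0\lesssim\|\mathcal B^LQ\|_{\CH^n}\lesssim N^n\big(H\|P\|_1\|P\|_0^\nu+e^{-cN}\big)+\|Q_{>N}\|_{\CH^n}.$$
We conclude by \eqref{newerror}.
\end{proof}

\subsection{Convergence: proof of Theorem \ref{thm-holder} in the smooth case}\label{sec-holder}
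Take the constant $c$ of the theorem small, and at most $\nu/4$. Put $\eps_0=\eps$, $\eps_{j+1}=\eps_j^{1+\nu/4}$ and $N_j=\eps_j^{-\mu}$. Starting from $g_0=\id$, let $P^{(j)}$ be the error of $g_j\rho g_j^{-1}$. Define $L_j$ and $v_j$ by \eqref{v} with $N=N_j$, and set $g_{j+1}=\phi_{v_j}^{-1}\circ g_j$. We claim that
\begin{equation}\label{ind}
\|P^{(j)}\|_0\leq\eps_j,\qquad\|P^{(j)}\|_m\leq\eps_j^{-1}.
\end{equation}

Assume this up to index $j$. For $i\leq j$ we have
$$\|P^{(i)}\|_1\lesssim\eps_i^{1-\nu/8},\qquad N_i^n+L_i\lesssim\eps_i^{-\nu/8},\qquad\|v_i\|_1\leq\eps_i^{1/2}.$$
Since $\|g_{i+1}-g_i\|_1\lesssim\|v_i\|_1\|g_i\|_1$, the map $g_j$ is $O(\eps^{1/2})$ close to the identity in $C^1$. So Lemma \ref{lem-kam} applies to $\psi=g_j\circ h$, with $H\lesssim\eps_j^{-\nu/4}$. The first two terms in \eqref{kam} are $\lesssim\eps_j^{1+\nu/2}$. The last two are $\lesssim\eps_j^2$, since $\|Q_{>N}\|_{\CH^n}\lesssim N^{n-m}\|P\|_m$. Also $\|P^{(j+1)}\|_m\lesssim\eps_j^{-1-\nu/8}$. For small $\eps_*$, this proves \eqref{ind} for $j+1$.

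Hence $g_j$ converges in $C^1$ to a diffeomorphism $g$ with $g\rho g^{-1}=\pi$. Theorem \ref{thm-main} provides a smooth conjugacy. \qed

\section{Grauert tubes and analytic rigidity}\label{sec-anal}

The analytic cases of Theorems \ref{thm-main}, \ref{thm-min} and \ref{thm-holder} follow from the smooth cases and the next proposition.

\begin{prop}\label{prop-anal}
Let $M$ be analytic and $\pi$ Diophantine. If $\rho=h\pi h^{-1}$ is an analytic action and $h$ is a smooth diffeomorphism, then there are analytic conjugacies arbitrarily $C^0$ close to $h$.
\end{prop}

\subsection{Grauert tubes}
For small $r$, the map $(x,\xi)\mapsto\exp_x(\mathrm i\xi)$ is a diffeomorphism from $\{|\xi|<r\}\subset TM$ onto a $K$-invariant neighborhood $M_r$ of $M$ in its complexification, which we realize in $V\otimes\C$ (see \cite{GS}). The maps $p$ and $\Pi$ and the coefficients of $\Delta$ extend holomorphically. For holomorphic $w$, put $|w|_r=\sup_{M_r}|w|$. We need three elementary facts, all uniform for small $r$.

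First, $M_r$ is the union of the images of the strip $|\mathrm{Im}\,t|<r$ under the complexified unit speed geodesics. The three lines theorem gives
\begin{equation}\label{three}
|w|_{(1-\eta)r}\leq\|w\|_0^\eta\,|w|_r^{1-\eta},\qquad0<\eta<1.
\end{equation}
Second, $M_{r-d}$ is at distance at least $cd$ from the boundary of $M_r$. By Cauchy's estimates, applied $i$ times in the second case,
\begin{equation}\label{cauchy}
\|w\|_m\lesssim r^{-m}|w|_r,\qquad\|\Delta^iv\|_0\leq(Ci/r)^{2i}|v|_r\quad(i\geq1).
\end{equation}
Third, let $F$ be an analytic self-map of $M$ with $|F-\iota|_r\leq cd$, where $0<d<r$. By Cauchy's estimates and the contraction principle, $F^{\pm1}$ are holomorphic on $M_{r-d}$, move its points by at most $|F-\iota|_r$, and satisfy
\begin{equation}\label{inverse}
F^{\pm1}(M_{r'})\subset M_{r'+d}\qquad(r'\leq r-d).
\end{equation}

\subsection{Initial approximation}

\begin{lemma}\label{lem-init}
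For every $q$, there are arbitrarily small $r_0>0$ and analytic diffeomorphisms $a$, arbitrarily $C^1$ close to $h$, such that the error of $a^{-1}\rho a$ satisfies $|P|_{r_0}\leq r_0^q$.
\end{lemma}

\begin{proof}
Let $a=p\circ S_Nh$ and $a'=p\circ S_N(h^{-1})$. They differ from $h$ and $h^{-1}$ by $O(N^{-\infty})$ in $C^1$. The kernel $\kappa$ is entire, and $\kappa(\cdot+\mathrm iy)$ is bounded in $L^1$ for $|y|\leq1$. So $S_N(h^{\pm1})$ extend to entire functions whose derivatives are bounded on $|\mathrm{Im}\,z|\leq1/N$, uniformly in $N$. It follows that
$$F=a'\circ a,\qquad F_s=a'\circ\rho(s)\circ a\circ\pi(s)^{-1}$$
are holomorphic and uniformly bounded on $M_{4r_0}$, where $r_0=c'/N$ and $c'>0$ depends on $h$ and $\rho$. They differ from $\iota$ by $O(N^{-\infty})$ on $M$, and hence on $M_{2r_0}$ by \eqref{three}. Since $\iota+P_s=F^{-1}\circ F_s$, \eqref{inverse} gives $|P|_{r_0}=O(N^{-\infty})$.
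\end{proof}

\subsection{Convergence: proof of Proposition \ref{prop-anal}}
We run the scheme of Section \ref{sec-holder} on $a^{-1}\rho a$, with $\beta=1$ and smaller truncation orders. The conjugacy $a^{-1}\circ h$ is $C^1$ close to the identity, so $H\lesssim1$. Put
$$\eps_0=r_0^q,\qquad\eps_{j+1}=\eps_j^{1+\nu/4},\qquad t_j=|\log\eps_j|,\qquad N_j=(t_j/r_0)^2,$$
$$\eta_j=\eta_0(1+\nu/4)^{-j/2},\qquad r_{j+1}=(1-2\eta_j)r_j.$$
Here $\eta_0$ is fixed so small that $r_j\geq r_0/2$ for all $j$. Once $r_0$ is small in terms of $q$, we have $\log N_j\leq4(1+j)|\log r_0|$, whereas $\eta_jt_j=q\eta_0(1+\nu/4)^{j/2}|\log r_0|$. Taking $q>m$ large, and then $r_0$ small, we obtain for all $j$
\begin{equation}\label{param}
N_j\leq\eps_j^{-\mu},\qquad\eps_j^{\eta_j}\leq N_j^{-\tau-4},\qquad N_j^{-1}\leq\eta_jr_j.
\end{equation}
We show by induction that
$$\|P^{(j)}\|_0\leq\eps_j,\qquad|P^{(j)}|_{r_j}\leq1.$$
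For $j=0$ this is Lemma \ref{lem-init}. Assume it up to index $j$.

\smallskip\noindent{\it Estimate on $M$.}
By \eqref{cauchy}, $\|P^{(j)}\|_m\leq\eps_j^{-1}$. Since $N_j\leq\eps_j^{-\mu}$, we get as in Section \ref{sec-holder} that $\|v_j\|_1\leq\eps_j^{1/2}$, and that the first two terms in \eqref{kam} are $\lesssim\eps_j^{1+\nu/2}$. The third is at most $\eps_j^2$, because $N_j\geq t_j^2$. For the fourth, use \eqref{cauchy} with $i=\lceil t_j\rceil$:
$$\|Q_{>N_j}\|_{\CH^n}\lesssim N_j^{n-2i}\|\Delta^iQ\|_{L^2}\lesssim N_j^n\Big(\frac{Ci}{r_jN_j}\Big)^{2i}\leq\eps_j^2.$$
The constants do not depend on $i$. Hence $\|P^{(j+1)}\|_0\leq\eps_{j+1}$.

\smallskip\noindent{\it Estimate on the tube.}
Let $r=(1-\eta_j)r_j$ and $d=\eta_jr_j/4$, so that $r_{j+1}=r-4d$. By \eqref{three} and \eqref{param}, $|P^{(j)}|_r\leq N_j^{-\tau-4}$. The operator $\mathcal A$ does not increase $|\cdot|_r$, so \eqref{v} gives $|v_j|_r\lesssim N_j^{-3}$. Both quantities are much smaller than $d$. Apply \eqref{inverse} to the three maps in
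$$\iota+P_s^{(j+1)}=\phi_{v_j}^{-1}\circ(\iota+P_s^{(j)})\circ(\phi_{v_j})^s.$$
We find that $P^{(j+1)}$ is holomorphic and bounded by $1$ on $M_{r_{j+1}}$, and that $\phi_{v_j}(M_{r_{j+1}})\subset M_{r_j}$. This completes the induction.

\smallskip
As before, $g_j$ converges in $C^1$ to a diffeomorphism $g$, which is $O(\eps_0^{1/2})$ close to the identity and satisfies $ga^{-1}\rho ag^{-1}=\pi$. The maps $g_j^{-1}=\phi_{v_0}\circ\cdots\circ\phi_{v_{j-1}}$ send $M_{r_0/2}$ holomorphically into the bounded set $M_{r_0}$. By Montel's theorem, $g^{-1}$ is analytic. Thus $a\circ g^{-1}$ is the required conjugacy. \qed

\end{document}
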